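\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\size}[1]{\lVert #1\rVert}

\begin{document}

\title{Parallel Algorithms for Rooted Connectivity in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study exact rooted and global edge connectivity in \emph{directed} graphs with polynomially bounded integer weights. We give a Monte Carlo algorithm with $\tO(m+n^{1.5})$ work and $\tO(\sqrt n)$ depth. The work improves the $\tO(n^2U)$ bound of Chekuri and Quanrud for weights at most $U$, and it is nearly linear when $m\ge n^{1.5}$. To our knowledge, no earlier algorithm has nearly linear work and sublinear depth, even for dense unweighted graphs.

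The bounds come from a reduction to polylogarithmically many maximum flows, each on $\tO(n)$ vertices, with nearly linear work and polylogarithmic depth outside the flow calls. It builds on the recent sequential algorithm of Fleischmann, Li, Saranurak and Wang. The main new ingredient is a deterministic divide-and-conquer construction of two edge-disjoint arborescences, which places that problem in $\mathsf{NC}$.

The same approach detects exactly when a graph under edge insertions becomes $k$-edge-connected, in $m^{1+o(1)}$ total time for every $k$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph with $n$ vertices, $m\ge n$ edges and integer weights $w:E\to[U]$. Fix a \emph{root} $r\in V$. An \emph{$r$-cut} is the set $\delta^-(S)$ of edges entering a nonempty set $S\subseteq V-r$. The least weight $\lambda$ of an $r$-cut is the \emph{rooted edge connectivity}. The \emph{global edge connectivity} is the least weight of an edge set whose deletion destroys strong connectivity. It is the smaller of the rooted connectivities of $G$ and of its reverse, so we concentrate on the rooted problem. An \emph{$r$-arborescence} is a spanning tree directed away from $r$.

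The \emph{work} of a parallel algorithm is its total number of operations, and its \emph{depth} is the length of its longest chain of dependent operations. We assume $m,U\le n^{O(1)}$, and $\tO(\cdot)$ omits factors polylogarithmic in $n$. A maximum flow computation returns an integral flow.

\paragraph{Rooted and global edge connectivity:}
The classical bounds are $O(mn\log(n^2/m))$, due to Hao and Orlin \cite{HO}, and $O(m\lambda\log(n^2/m))$, due to Gabow \cite{Gabow}. Chekuri and Quanrud \cite{CQ} obtained $\tO(n^2U)$ time for simple graphs. Cen et al.\ \cite{CLN} reduced the weighted problem to $\tO(\min\{\sqrt n,n/m^{1/3}\})$ maximum flows. Very recently, Fleischmann, Li, Saranurak and Wang \cite{FLSW} reduced it to maximum flows of total size $\tO(m)$, which gives $m^{1+o(1)}$ time by \cite{CKLPPS}.

All of these algorithms are sequential. For $(s,t)$-flow, van den Brand, Gholizadeh, Jiang and de Vos \cite{BGJV} achieved $\tO(m+n^{1.5})$ work and $\tO(\sqrt n)$ depth. Running their algorithm for all $n-1$ sinks finds a minimum $r$-cut, but takes cubic work on dense graphs. Substituting it into \cite{FLSW} does not help, for two reasons. The networks of \cite{FLSW} have a vertex for every edge of $G$, so the work becomes $\tO(m^{1.5})$, which is again cubic. The steps between the flow calls are also sequential. We show that the bounds for a single flow hold for the whole problem.

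\begin{theorem}\label{thm:main}
In a directed graph with polynomially bounded integer weights, a minimum $r$-cut and a global minimum cut can be computed with high probability in $\tO(m+n^{1.5})$ work and $\tO(\sqrt n)$ depth.
\end{theorem}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|l|}
\hline
Work & Depth & \\ \hline
$O(mn\log(n^2/m))$ & sequential & Hao and Orlin \cite{HO}. \\ \hline
$O(m\lambda\log(n^2/m))$ & sequential & Gabow \cite{Gabow}. \\ \hline
$\tO(n^2U)$ & sequential & Chekuri and Quanrud \cite{CQ}. Simple graphs. \\ \hline
$m^{1+o(1)}\min\{\sqrt n,n/m^{1/3}\}$ & sequential & Cen et al.\ \cite{CLN}, with \cite{CKLPPS}. \\ \hline
$m^{1+o(1)}$ & sequential & Fleischmann et al.\ \cite{FLSW}. \\ \hline
$\tO(mn+n^{2.5})$ & $\tO(\sqrt n)$ & One flow \cite{BGJV} for each sink. \\ \hline
$\tO(m+n^{1.5})$ & $\tO(\sqrt n)$ & Theorem~\ref{thm:main}. \\ \hline
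\end{tabular}
\caption{Bounds for exact rooted edge connectivity in directed graphs. All but the first two algorithms are randomized.}
\end{table}

For $m\ge n^{1.5}$, Theorem~\ref{thm:main} also replaces the factor $m^{o(1)}$ in the sequential bound of \cite{FLSW} by a polylogarithmic one. The theorem follows from a reduction that works with any flow algorithm.

\begin{theorem}\label{thm:reduction}
A minimum $r$-cut can be computed with high probability using
\begin{enumerate}
\item $O(\log^2 n)$ maximum flows on graphs with $O(n\log n)$ vertices and $O(m+n\log n)$ edges,
\item $\tO(1)$ maximum flows on graphs with $O(n)$ vertices and edges, and
\item $\tO(m)$ additional work and $\tO(1)$ additional depth.
\end{enumerate}
All capacities are polynomially bounded integers.
\end{theorem}

Conversely, minimum $(s,t)$-cut is a special case of minimum $r$-cut. Take $r=s$, and add an edge of weight $mU+1$ from $t$ to every other vertex, so that the sink side of every minimum $r$-cut contains $t$. Hence any improvement of Theorem~\ref{thm:main} would give the same improvement for minimum $(s,t)$-cut.

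\paragraph{Disjoint arborescences:}
By Edmonds' theorem \cite{Edmonds}, a multigraph with rooted connectivity at least $2$ has two edge-disjoint $r$-arborescences. Tarjan \cite{Tarjan} finds them by depth-first search, and \cite{FLSW} calls his algorithm in every iteration. This is the main obstacle to low depth, and we remove it as follows. A \emph{search} takes a directed graph and a source, and returns any arborescence spanning the vertices reachable from the source.

\begin{theorem}\label{thm:two}
Let $H$ be a directed multigraph with $m$ edges, maximum in-degree $\Delta$, and $r$-rooted edge connectivity at least $2$. Two edge-disjoint $r$-arborescences of $H$ can be found deterministically with $O(\log m)$ searches in graphs of size $O(m\Delta)$, plus $\tO(m\Delta)$ work and $\tO(1)$ depth. In particular, the problem is in $\mathsf{NC}$.
\end{theorem}

\paragraph{Connectivity under insertions:}
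Saranurak, Xie and Zhou \cite{SXZ} maintain the connectivity of an unweighted directed graph under insertions, up to value $k$, in $O(km\log n)$ total time. For a single threshold $k$, we remove the dependence on $k$ and allow weights.

\begin{theorem}\label{thm:incremental}
Let $k\le n^{O(1)}$ be a positive integer, and let $G$ undergo insertions of weighted edges, up to $m$ edges in all. There is a randomized algorithm with total time $m^{1+o(1)}$ that reports after each insertion whether the rooted (or global) edge connectivity is at least $k$. All answers are correct with high probability, even if the insertions depend on earlier answers.
\end{theorem}

\subsection{Key ideas}

The outer loop is due to Fleischmann et al.\ \cite{FLSW}. To test whether $\lambda\ge k$, it keeps an arborescence $T$. A flow computation followed by randomized rounding selects a set $F$ with one edge entering each vertex other than $r$, such that the multigraph $T+F$ has rooted connectivity $2$. This multigraph is split into two arborescences, and a random one replaces $T$. For a fixed cut of weight less than $k$, the number of tree edges in the cut, minus one, shrinks by a constant factor in expectation. The counting arguments behind this scheme are theirs, and we include proofs in the form that we need.

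Our main idea concerns the split. It is enough to find a directed $s$-$t$ numbering of the line graph of $T+F$. This is an order, with two roots at its ends, in which every other vertex has an earlier and a later in-neighbor. Such orders are known to exist \cite{Whitty,CR}. We build one by dividing the vertices into two parts, each reachable within itself from its own root, and recursing on both parts at once. Balanced partitions of this kind exist by a theorem of Lov\'asz \cite{Lovasz}. We show that a constant number of searches finds one.

The second idea shrinks the flow network. If tree paths are described through a centroid decomposition, then the path between the ends of an edge has just two halves. The half at the head has only $O(\log n)$ possible values for each head. Edges that share this half can share one network vertex, which leaves $O(n\log n)$ vertices.

\paragraph{Recent related work.}
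Almost-linear time approximation algorithms \cite{JLSW,Mosenzon,Quanrud} preceded \cite{FLSW}. Fleischmann, Saranurak, Wang and Zhou \cite{FSWZ} have since extended the method of \cite{FLSW} to sequential arborescence packing. Our results do not cover packings of more than two arborescences, vertex connectivity, or edge deletions. We also do not obtain nearly linear work with sublinear depth on sparse graphs. By Theorem~\ref{thm:reduction}, that would follow from the corresponding result for maximum flow.

\section{Two disjoint arborescences}\label{sec:two}

This section proves Theorem~\ref{thm:two}. Section~\ref{sec:partition} gives the key step, the \emph{Balanced Partition Lemma}. Section~\ref{sec:numbering} applies it recursively. Section~\ref{sec:search} implements searches by maximum flows.

We use the standard deterministic parallel algorithms for sorting, prefix sums, list ranking, pointer jumping and Euler tours of forests \cite{JaJa}. We call a computation \emph{elementary} if it takes nearly linear work and polylogarithmic depth. Searches in vertex-disjoint graphs can be combined into one search by adding a common source.

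\subsection{The Balanced Partition Lemma}\label{sec:partition}

Let $D$ be a directed graph with two \emph{roots} $r_1,r_2$ that have no entering edges. The other vertices are \emph{inner}. We call $D$ \emph{two-rooted} if every inner vertex $v$ has a path from $r_1$ and a path from $r_2$ that share only $v$. The \emph{mass} $\size{X}$ of a vertex set $X$ is the number of inner vertices in it.

\begin{lemma}[Balanced Partition Lemma]\label{lem:partition}
Let $D$ be two-rooted with $N\ge2$ inner vertices. With $O(1)$ searches in graphs of size $O(|E(D)|)$ and an elementary computation, one can partition its vertices into $X_1\ni r_1$ and $X_2\ni r_2$ so that, for $i=1,2$:
\begin{enumerate}
\item every vertex of $X_i$ is reachable from $r_i$ in $D[X_i]$, and
\item $\size{X_i}\le 3N/4$.
\end{enumerate}
\end{lemma}

The plan is to reserve a path for $X_2$, and then to grow $X_1$ around that path by adding small subtrees.

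\begin{proof}
In this proof a \emph{forest} is a spanning forest of $D$ made of two arborescences, rooted at $r_1$ and $r_2$. After possibly exchanging the names of the roots, we will find a path $P$ starting at $r_2$ and a forest $B'$ with the following properties.
\begin{enumerate}
\item[(a)] For every vertex $x\notin P$, the subtree of $x$ in $B'$ avoids $P$ and has mass at most $N/2$.
\item[(b)] The set $R$ of vertices reachable from $r_1$ in $D-V(P)$ has mass at least $N/4$.
\end{enumerate}

\emph{Reserving a path.}
Compute any forest $B$. Suppose first that no inner vertex has a subtree of mass greater than $N/2$. Name the roots so that the tree of $r_1$ has mass at most $N/2$. Let $P$ be the single vertex $r_2$, and let $B'=B$. Then (a) holds, and $R$ contains every inner vertex.

Otherwise, let $c$ be a deepest inner vertex whose subtree has mass greater than $N/2$. Find paths $P_1$ from $r_1$ to $c$ and $P_2$ from $r_2$ to $c$ that share only $c$. This takes two augmentations with unit vertex capacities, each found by a search, followed by list ranking. Let $R_1$ be the set reachable from $r_1$ in $D-V(P_2)$, and define $R_2$ symmetrically.

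Every inner vertex $v\ne c$ lies in $R_1\cup R_2$. Indeed, one of the two paths from the roots to $v$ avoids $c$. Let $y$ be its last vertex on $P_1\cup P_2$. If $y\in P_1$, then following $P_1$ to $y$ and continuing along that path to $v$ avoids $P_2$. The case $y\in P_2$ is symmetric. We can therefore name the roots so that $\size{R_1}\ge (N-1)/2\ge N/4$. Taking $P=P_2$ gives (b).

Obtain $B'$ from $B$ by making each vertex of $P-r_2$ a child of its predecessor on $P$. A chain of parents in $B'$ agrees with $B$ until it meets $P$, and then follows $P$ back to $r_2$. So $B'$ is a forest. For $x\notin P$, it also follows that the subtree of $x$ in $B'$ avoids $P$ and is contained in its subtree in $B$. If $x$ is a descendant of $c$ in $B$, this subtree has mass at most $N/2$ by the choice of $c$. If $x$ is not a descendant of $c$, then its subtree in $B'$ contains no $B$-descendant of $c$, because a chain of parents from such a vertex meets $P$ at $c$ or sooner. Its mass is then less than $N/2$. This proves (a).

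\emph{Growing the first part.}
Search $D-V(P)$ from $r_1$, and list $R$ as $x_0=r_1,x_1,x_2,\dots$ in a preorder of the search tree. Let $Y_j$ be the union of the subtrees of $x_0,\dots,x_j$ in $B'$. Every vertex of $Y_j$ is reachable from $r_1$ in $D[Y_j]$. The complement of $Y_j$ contains $r_2$, omits $r_1$, and is closed under taking parents in $B'$. Hence each of its vertices is reachable from $r_2$ within the complement.

By (b), there is a least $j$ with $\size{Y_j}\ge N/4$. By (a), each subtree adds mass at most $N/2$, so $\size{Y_j}\le 3N/4$. Take $X_1=Y_j$, and let $X_2$ be its complement. To find $Y_j$, use pointer jumping to label each vertex with the least $i$ such that it lies in the subtree of $x_i$ (or $\infty$ if there is none), and sort the labels.
\end{proof}

\subsection{From partitions to arborescences}\label{sec:numbering}

\begin{lemma}\label{lem:numbering}
Let $D$ be two-rooted with $N$ inner vertices. With $O(\log N)$ searches in graphs of size $O(|E(D)|)$ and an elementary computation, one can order its vertices so that $r_1$ is first, $r_2$ is last, and every inner vertex has an earlier in-neighbor and a later in-neighbor.
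\end{lemma}

\begin{proof}
If $N=1$, the inner vertex has edges from both roots, and we place it between them. Otherwise, compute $X_1,X_2$ by Lemma~\ref{lem:partition}. Form $D_1$ by contracting $X_2$ into $r_2$ and deleting the edges with head in $X_2$. Form $D_2$ symmetrically, contracting $X_1$ into $r_1$.

We claim that $D_1$ is two-rooted. By Menger's theorem, it suffices to show that for every inner vertex $v$ of $D_1$ and every vertex $x\ne v$, some path from a root to $v$ avoids $x$. If $x=r_2$, take a path from $r_1$ in $D[X_1]$. If $x\in X_1$, then one of the two paths to $v$ in $D$ avoids $x$. Keep the part from its last visit to $X_2$ onward, or the whole path if it does not visit $X_2$. This proves the claim, and $D_2$ is two-rooted by symmetry.

Order $D_1$ and $D_2$ recursively and in parallel. Output $r_1$, the inner vertices of $D_1$ in their order, the inner vertices of $D_2$ in their order, and $r_2$. An edge from $r_2$ in $D_1$ represents an edge from a vertex of $X_2$, and all of $X_2$ comes after $X_1$. The symmetric statement holds in $D_2$. So the order has the required property.

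The recursion has $O(\log N)$ levels. Each edge passes only to the subproblem in which its head is inner. The subproblems of one level thus have total size $O(|E(D)|)$, and their searches combine into $O(1)$ searches.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Delete loops and edges entering $r$. Let $D$ have roots $r_1,r_2$ and one inner vertex for each edge of $H$. Consider an edge $e=(u,v)$ of $H$. If $u=r$, its in-neighbors in $D$ are $r_1$ and $r_2$. Otherwise they are the edges of $H$ that enter $u$. Thus $D$ has size $O(m\Delta)$.

The graph $D$ is two-rooted. The two paths to $e$ are immediate if $u=r$. Otherwise $H$ has two edge-disjoint simple paths from $r$ to $u$. Neither contains $e$, so they give paths in $D$ from $r_1$ and $r_2$ that share only $e$.

Let $\prec$ be the order from Lemma~\ref{lem:numbering}. For each vertex $v\ne r$ of $H$, let $\alpha_v$ and $\beta_v$ be the first and last edges entering $v$ in this order. They are distinct, since $v$ has in-degree at least $2$. For every edge $e=(u,v)$ with $u\ne r$, the lemma gives
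\[
\alpha_u\prec e\prec\beta_u .
\]
The edges $\alpha_v$ therefore increase strictly along any directed path that they form, so they contain no directed cycle. Since exactly one of them enters each $v\ne r$, they form an $r$-arborescence. The edges $\beta_v$ decrease along paths, and likewise form an $r$-arborescence.

Finally, a search is in $\mathsf{NC}$: compute distances by repeated matrix squaring, and let each reachable vertex choose an in-neighbor closer to the source.
\end{proof}

\subsection{Searches from maximum flows}\label{sec:search}

One maximum flow finds the \emph{set} of vertices reachable from a source. Give the edges large capacities, and join every other vertex to a new sink by an edge of capacity $1$. The saturated sink edges mark the reachable vertices. The flow may contain cycles, however, so it does not directly give an arborescence.

To get one, we use the following result of Schudy \cite{Schudy}. The strongly connected components of a graph of size $N$ can be found, with high probability, by polylogarithmically many multi-source reachability queries on graphs of size $O(N)$ and a randomized elementary computation. The idea of keeping an in-tree together with an out-tree, used below, appears in work of Kao and Klein \cite{KK}.

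\begin{lemma}\label{lem:search}
A search in a graph of size $O(n)$ can be performed with high probability by $\tO(1)$ maximum flows on graphs of size $O(n)$ and a randomized elementary computation.
\end{lemma}

\begin{proof}
Discard the unreachable vertices, and add an edge from every other vertex to the source. The resulting graph is strongly connected, and no arborescence rooted at the source uses a new edge.

A \emph{tree pair at $z$} consists of a spanning tree directed away from $z$ and a spanning tree directed toward $z$. From a tree pair at $z$ we get an out-tree at any vertex $x$ as follows. Take the path from $x$ to $z$ in the in-tree. In the out-tree, remove the parent of $x$, and make each other vertex of the path a child of its predecessor. Every chain of parents meets the path, at $z$ or sooner, and then leads to $x$. An in-tree at $x$ is obtained symmetrically. This \emph{rerooting} is elementary, so it suffices to find a tree pair at some vertex.

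We do so recursively. The input is a strongly connected loopless multigraph $H$ and a set $Q$ of edges that meets every directed cycle. Initially $Q$ contains all edges. If $|Q|\le1$, then some vertex $z$ lies on every cycle. Choosing any entering edge and any leaving edge for each other vertex gives a tree pair at $z$.

If $|Q|\ge2$, split $Q$ evenly into $Q_1$ and $Q_2$, and compute the strongly connected components of $H-Q_2$. In each component, $Q_1$ meets every cycle. Let $H'$ be obtained from $H$ by contracting the components and deleting loops. Then $H'$ is strongly connected, and $Q_2$ meets all its cycles. Recurse on $H'$ and on the components with at least two vertices, all in parallel.

To combine the answers, let $z$ be the root of the tree pair in the component that is the root of the pair for $H'$. The out-tree of $H'$ enters every other component at one vertex. Rerooting the component's out-tree there gives an out-tree of $H$ at $z$. The in-tree is built symmetrically.

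There are $O(\log n)$ levels, and each edge passes to at most one subproblem. Each level therefore needs one computation of strongly connected components, on a disjoint union of size $O(n)$.
\end{proof}

\section{Edge connectivity}\label{sec:edge}

This section proves Theorems~\ref{thm:main}, \ref{thm:reduction} and~\ref{thm:incremental}. Fix an integer threshold $k\ge1$. Section~\ref{sec:network} takes an arborescence and finds either a cut of weight less than $k$ or a certain flow. Section~\ref{sec:update} uses that flow to update the arborescence, and Section~\ref{sec:threshold} bounds the number of updates. The algorithms are assembled in Sections~\ref{sec:algorithm} and~\ref{sec:incremental}.

Delete loops and edges entering $r$, and add an edge $(r,v)$ of weight $0$ for every $v\ne r$. No $r$-cut changes weight, and the new edges form an arborescence $T_0$.

\subsection{A flow network with few vertices}\label{sec:network}

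Let $T$ be an $r$-arborescence of $G$. For an edge $e=(u,v)$ of $G$, let $T(e)$ be the set of edges on the undirected path between $u$ and $v$ in $T$.

We use the centroid decomposition of the undirected tree $T$. The whole tree is a \emph{piece}. Removing a centroid from a piece leaves subtrees with at most half as many vertices, and these are again pieces. Each vertex lies in $O(\log n)$ pieces, and computing them is elementary. Let $C(e)$ be the smallest piece containing both ends of $e$. Its centroid lies on the tree path between those ends.

Define an acyclic network $M_T$ without capacities. It has a node $s_v$ for each $v\ne r$, a node $z_e$ for each $e\in E$, a node $t_f$ for each $f\in T$, and a node $b_{v,C}$ for each piece $C$ and each $v\in C$. Its arcs are as follows.
\begin{enumerate}
\item For each $e=(u,v)\in E$, there are arcs $s_v\to z_e$, \ $z_e\to b_{u,C(e)}$ and $z_e\to b_{v,C(e)}$.
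\item Let $v$ be a vertex of a piece $C$ other than its centroid. Let $v'$ be the next vertex on the tree path from $v$ to the centroid, and let $f$ be the tree edge joining them. There are arcs $b_{v,C}\to b_{v',C}$ and $b_{v,C}\to t_f$.
\end{enumerate}
By construction,
\begin{equation}\label{eq:reach}
z_e\text{ reaches }t_f\quad\Longleftrightarrow\quad f\in T(e).
\end{equation}
For a positive integer $q$, a \emph{$q$-flow for $T$} is a nonnegative integral flow in $M_T$ in which every $s_v$ supplies $q$ units and every $t_f$ absorbs $q$ units. Its \emph{load} $x\in\mathbb{Z}^E$ records the flow $x_e$ through each $z_e$.

Finding a $k$-flow with $x\le w$ is the flow problem of \cite{FLSW}, scaled by $k$ and with a different representation of the tree paths. We now solve it without giving the nodes $z_e$ to the flow algorithm.

\begin{lemma}\label{lem:network}
Given $T$ and $k$, one can find either an $r$-cut of weight less than $k$ or a $k$-flow for $T$ with load $x\le w$. This takes an elementary computation and two maximum flows on graphs with $O(n\log n)$ vertices and $O(m+n\log n)$ edges.
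\end{lemma}

\begin{proof}
Let $E_{v,C}$ be the set of edges $e$ with head $v$ and $C(e)=C$. Form a network $\bar M_T$ by merging, for each nonempty $E_{v,C}$, the nodes $z_e$ with $e\in E_{v,C}$ into one node $a_{v,C}$. The arcs at this node are
\begin{align*}
s_v&\to a_{v,C} &&\text{with capacity } w(E_{v,C}),\\
a_{v,C}&\to b_{u,C} &&\text{with capacity } w_e,\text{ for each } e=(u,v)\in E_{v,C},\\
a_{v,C}&\to b_{v,C} &&\text{with infinite capacity.}
\end{align*}
Arcs leaving the nodes $b_{v,C}$ also have infinite capacity. The value $kn$ can stand for infinity. Add a source with an arc of capacity $k$ to each $s_v$, and a sink with an arc of capacity $k$ from each $t_f$. This network has the stated size. Compute a maximum flow in it.

\emph{Case 1: the value is $k(n-1)$.}
Consider a node $a_{v,C}$. Let $g_e$ be the flow on the arc of $e\in E_{v,C}$, and let $h$ be the flow to $b_{v,C}$. The capacity of the entering arc gives
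\[
h\le\sum_{e\in E_{v,C}}(w_e-g_e).
\]
Using prefix sums, write $h=\sum_e h_e$ with integers $0\le h_e\le w_e-g_e$. In $M_T$, for each $e=(u,v)\in E_{v,C}$, send $g_e+h_e$ units from $s_v$ to $z_e$. Forward $g_e$ of them to $b_{u,C}$ and $h_e$ of them to $b_{v,C}$. Keeping the flow on the other arcs gives a $k$-flow with $x_e=g_e+h_e\le w_e$.

\emph{Case 2: the value is less than $k(n-1)$.}
Find the source side $Z$ of a minimum cut by reachability in the residual network, which takes one more maximum flow. No infinite arc leaves $Z$. Let
\[
A=\{v: s_v\in Z\},\qquad J=\{f\in T: t_f\in Z\},
\]
and let $E^*$ be the set of edges $e$ with head in $A$ and $T(e)\not\subseteq J$.

We claim that the arcs leaving $Z$ that are incident to the nodes $a_{v,C}$ have total capacity at least $w(E^*)$. Fix $v\in A$ and a nonempty $E_{v,C}$. If $a_{v,C}\notin Z$, then the arc from $s_v$ pays for all of $E_{v,C}$. If $a_{v,C}\in Z$, then $b_{v,C}\in Z$. In that case each $e=(u,v)\in E_{v,C}\cap E^*$ has $b_{u,C}\notin Z$, since otherwise the infinite arcs would force $T(e)\subseteq J$. So the arc of $e$ leaves $Z$, which proves the claim. Adding the source and sink arcs that leave $Z$, we get
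\[
k(n-1-|A|)+w(E^*)+k|J|<k(n-1).
\]

Let $S_1,S_2,\dots$ be the components of the undirected forest $(V,J)$. We have $T(e)\subseteq J$ exactly when both ends of $e$ lie in one component. Also $|J|=\sum_i(|S_i|-1)$. The inequality above is therefore
\[
\sum_i\Bigl(w\bigl(E^*\cap\delta^-(S_i)\bigr)+k\,|S_i\setminus A|-k\Bigr)<0 .
\]
Some term is negative. For that term $S_i\subseteq A$, so $r\notin S_i$ and $\delta^-(S_i)\subseteq E^*$. Hence $w(\delta^-(S_i))<k$. We find such a set by evaluating all the components that omit $r$.
\end{proof}

\subsection{Updating the arborescence}\label{sec:update}

The next lemma is a parallel form of the marginal contraction step of \cite{FLSW}. We round the flow by repeated halving along Euler tours, as in Cohen \cite{Cohen}. Before that, we pad it to a power of two, following a device of Alon \cite{Alon}. Write $\one_T\in\{0,1\}^E$ for the indicator vector of $T$.

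\begin{lemma}\label{lem:update}
Given a $k$-flow for $T$ with load $x$, one can sample an $r$-arborescence $T'$ with
\[
\E[\one_{T'}]=(1-p)\,\one_T+p\,\frac{x}{k},
\]
where $p\in(1/4,1/2]$ depends only on $k$. This takes $O(\log n)$ searches in graphs of size $O(n)$ and an elementary computation.
\end{lemma}

\begin{proof}
Let $K$ be the power of two with $k\le K<2k$, and let $p=k/(2K)$. Since $T(f)=\{f\}$ for $f\in T$, there is a $1$-flow with load $\one_T$: for each $f=(u,v)\in T$, send one unit from $s_v$ through $z_f$ to $t_f$. Adding $K-k$ copies of it to the given flow produces a $K$-flow with load $x+(K-k)\one_T$.

\emph{Rounding.}
Suppose $g$ is a $q$-flow with $q$ even. Every node is incident to an even number of arcs with odd flow. Pair these arcs at each node. Ignoring directions, this divides them into closed trails, which we orient by list ranking. Let $\sigma$ be $+1$ on arcs traversed forward, $-1$ on arcs traversed backward, and $0$ on arcs with even flow. Then $\sigma$ is a circulation, and both $(g+\sigma)/2$ and $(g-\sigma)/2$ are nonnegative and integral. They are thus $(q/2)$-flows. Choose one with a fair coin. The result has expectation $g/2$.

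After $\log_2K=O(\log n)$ such steps we have a $1$-flow. Its load is $\one_F$ for a set $F$ with exactly one edge entering each $v\ne r$, and
\[
\E[\one_F]=\frac{x+(K-k)\one_T}{K}.
\]
By \eqref{eq:reach}, a path decomposition of this flow gives a bijection $\pi:F\to T$ with $\pi(e)\in T(e)$. We use $\pi$ only in the analysis.

\emph{Splitting.}
Let $H$ be the multigraph $T+F$, in which an edge of $T\cap F$ appears twice. We claim that at least two edges of $H$ enter each nonempty $S\subseteq V-r$. At least one edge of $T$ enters $S$, so suppose that exactly one does. Then $T[S]$ is a forest with $|S|-1$ edges, and hence is connected. If no edge of $F$ entered $S$, then $F$ would have $|S|$ edges with both ends in $S$. The map $\pi$ would send them injectively into $T[S]$, which is impossible. This proves the claim.

Every vertex other than $r$ has in-degree $2$ in $H$. Theorem~\ref{thm:two}, with $\Delta=2$, thus partitions $H$ into two $r$-arborescences. Let $T'$ be one of them, chosen with a fresh fair coin. Then $\E[\one_{T'}]=(\one_T+\E[\one_F])/2$, which is the stated vector.
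\end{proof}

\subsection{Rooted connectivity for a fixed threshold}\label{sec:threshold}

Consider the following process, starting from $T_0$. In round $i=0,1,\dots$, either the process stops, or a $k$-flow for $T_i$ is supplied and $T_{i+1}$ is drawn by Lemma~\ref{lem:update} with fresh coins. The supplied flow may depend on everything that happened earlier.

\begin{lemma}\label{lem:rounds}
Fix a nonempty set $S\subseteq V-r$. Call a round \emph{light} if a flow is supplied in it and the load satisfies $x(\delta^-(S))<k$. The probability that the first $\ell$ rounds are all light is at most $n(3/4)^{\ell-1}$.
\end{lemma}

\begin{proof}
Let $d_i=|T_i\cap\delta^-(S)|-1$, which is an integer between $0$ and $n$. Condition on the history up to and including the flow supplied in round $i$. If the round is light, Lemma~\ref{lem:update} gives
\[
0\le\E[d_{i+1}]=(1-p)(d_i+1)+p\,\frac{x(\delta^-(S))}{k}-1<(1-p)\,d_i\le\tfrac34 d_i .
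\]
In particular, the strict inequality shows that $d_i\ge1$ in a light round.

Let $Y_i=d_i$ if rounds $0,\dots,i-1$ are all light, and let $Y_i=0$ otherwise. Then $\E[Y_{i+1}]\le\frac34\E[Y_i]$, so $\E[Y_{\ell-1}]\le n(3/4)^{\ell-1}$. If the first $\ell$ rounds are light, then $Y_{\ell-1}\ge1$. Markov's inequality completes the proof.
\end{proof}

\subsection{Algorithm for rooted edge connectivity}\label{sec:algorithm}

We combine the three lemmas with a binary search on $k$.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
To test a threshold $k$, run the process of Section~\ref{sec:threshold} for $\ell=\Theta(\log n)$ rounds, applying Lemma~\ref{lem:network} in each round. If that lemma returns a cut of weight less than $k$, stop and return the cut. If it returns a flow in all $\ell$ rounds, report that $\lambda\ge k$.

The test can err only if $\lambda<k$. In that case, fix the sink side $S$ of a minimum $r$-cut. Every supplied flow has $x(\delta^-(S))\le w(\delta^-(S))<k$, so an error requires $\ell$ light rounds. By Lemma~\ref{lem:rounds}, a suitable $\ell$ makes the error probability smaller than any given inverse polynomial.

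Start with any singleton cut, whose weight is at most $mU$, and use binary search on $k$, keeping the lightest cut found. This takes $O(\log n)$ tests. If all of them are correct, the final cut is a minimum $r$-cut.

There are $O(\log^2n)$ rounds in total. Each uses the two maximum flows of Lemma~\ref{lem:network}, $O(\log n)$ searches in graphs of size $O(n)$, and an elementary computation on $\tO(m)$ items. Lemma~\ref{lem:search} replaces each search by $\tO(1)$ maximum flows on graphs of size $O(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite{BGJV}, a minimum-cost flow, and hence a maximum flow, in a graph with $n'$ vertices, $m'$ edges and polynomially bounded integer data can be computed with high probability in $\tO(m'+(n')^{1.5})$ work and $\tO(\sqrt{n'})$ depth. Apply this to the $\tO(1)$ calls of Theorem~\ref{thm:reduction}, which have $n'=\tO(n)$ and $m'=\tO(m)$, and take a union bound over their failures. For the global minimum cut, run the algorithm on $G$ and on its reverse, and keep the lighter cut.
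\end{proof}

\subsection{Edge connectivity under insertions}\label{sec:incremental}

Lemma~\ref{lem:rounds} does not require all rounds to use the same graph. When a round has no feasible flow, we can therefore wait for insertions to provide one.

We use the following result of Chen, Kyng, Liu, Meierhans and Probst Gutenberg \cite{CKLMP}. Consider a network that undergoes edge insertions, with $m'$ edges in all and polynomially bounded integer data. A deterministic algorithm with total time $(m')^{1+o(1)}$ reports the first moment at which the minimum cost of a flow is at most a given threshold. By adding an arc of cost $-1$ from the sink to the source, it also detects when the maximum flow reaches a given value.

\begin{proof}[Proof of Theorem~\ref{thm:incremental}]
It suffices to treat rooted connectivity, since the global problem is answered by two copies, on $G$ and its reverse. We run $\ell=\Theta(\log n)$ rounds. At the start of round $i$, build $\bar M_{T_i}$ for the current graph, and start the algorithm of \cite{CKLMP} with target value $k(n-1)$. We include a node $a_{v,C}$ even if $E_{v,C}$ is still empty. When an edge $e=(u,v)$ is inserted, find $C=C(e)$ in $O(\log n)$ time. Then insert the arcs $s_v\to a_{v,C}$ and $a_{v,C}\to b_{u,C}$, each with capacity $w_e$. Up to merging parallel arcs, this maintains $\bar M_{T_i}$.

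While the flow value is below the target, answer ``no''. These answers are correct by Case~2 of Lemma~\ref{lem:network}. When the target is reached, compute a $k$-flow by Case~1 and draw $T_{i+1}$. Start the next round before answering for the current insertion. Once all $\ell$ rounds are complete, answer ``yes'' from then on. Each round takes $m^{1+o(1)}$ time, using \cite{CKLMP,CKLPPS} for the flows and breadth-first search for the searches.

Until the first ``yes'', all answers are the same. For bounding the probability of an early ``yes'', we may therefore regard the insertion sequence as fixed in advance. Let $\tau$ be the last time in this sequence at which $\lambda<k$. If there is no such time, no error is possible. Otherwise, fix a nonempty $S\subseteq V-r$ with $w(\delta^-(S))<k$ at time $\tau$. The same inequality holds at all earlier times. An incorrect ``yes'' means that all $\ell$ rounds were completed by time $\tau$, and then all of them were light for $S$. By Lemma~\ref{lem:rounds}, this has probability at most $n(3/4)^{\ell-1}$.
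\end{proof}

\end{document}
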